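\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Ricci flow on closed manifolds with cusped hyperbolic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ricci flow on closed manifolds of dimension $n\geq4$ obtained by gluing finite-volume hyperbolic manifolds along their cusps by affine maps. On every such manifold we find an open set of initial metrics for which the flow exists for all time and is of Type III. After rescaling, the flow pulls the manifold apart along the gluing hypersurfaces and converges to the complete hyperbolic pieces. Thus the formation of cusps, by which the Ricci flow finds the geometric decomposition of a three-manifold, also takes place in dimension four and in all higher dimensions.
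\end{abstract}

\section*{0. Introduction}

In dimension three the Ricci flow finds Thurston's decomposition. Hamilton \cite{Ha99} showed that a volume-normalized flow with bounded curvature which neither converges nor collapses must pull the manifold apart along incompressible tori, with complete hyperbolic manifolds of finite volume appearing in the limit. Perelman \cite{P} extended this picture to flows with surgery. Bamler \cite{Ba18} proved that the surgeries eventually stop and that the solution is then of Type III, which means that $|\Rm|\leq C/t$.

To see whether the flow can play a similar role in dimension four, Isenberg, Jackson and Lu \cite{IJL} examined it on locally homogeneous closed 4-manifolds. The immortal solutions in their families are all of Type III. This is now known for every homogeneous flow \cite{Bo}, and the blow-downs subconverge to expanding solitons \cite{BL}. These results concern manifolds which carry a single geometry. For general manifolds there are structure theorems. Fang, Zhang and Zhang \cite{FZZ} extended Hamilton's alternatives to dimension four, with complete Einstein manifolds of finite volume in place of the hyperbolic pieces, and Bamler \cite{Ba20} obtained a thick-thin decomposition for immortal flows in every dimension. These theorems say what a solution may do, but they do not show that cusps ever form. The stability theorem for cusped hyperbolic manifolds \cite{Ba14} starts from a complete metric in which the cusps are already present, and the immortal flows of \cite{DO} develop orbifold points. In dimension at least five one can multiply a three-dimensional flow by an Einstein manifold. We know of no earlier Ricci flow on a closed 4-manifold whose thick part converges to a noncompact manifold.

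In this paper we consider closed manifolds $M^n$, $n\geq4$, which are glued from cusped hyperbolic manifolds by affine maps. In dimension four these include all orientable closed manifolds having a geometric decomposition, in the sense of \cite{Hi}, into cusped pieces modelled on $H^4$. We join the pieces deep in their cusps by necks, whose profile is arbitrary. For the resulting metric, and for all metrics $C^0$-close to it, we prove that (a) the Ricci flow exists for all time and is of Type III; (b) after rescaling, it converges to the complete hyperbolic pieces at a rate which is a power of $t$; and (c) the rest of $M$ consists of tubes around the gluing hypersurfaces, whose rescaled volume tends to zero. The precise statement is Theorem 1.

The difficulty is that a neck is never close to an Einstein metric, so no stability theorem applies to it. We use the volume of the cross-sections to build a barrier which is valid across the whole neck. The barrier shows that the non-hyperbolic region retreats into the cusps. Since the cross-sections keep shrinking, we can restore the symmetry of the neck at regular intervals by averaging, and this prevents errors from accumulating.

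Several ingredients come from earlier work. Curvature estimates for invariant flows over a one-dimensional base, of the kind in Proposition 1, are found in \cite{HI}, \cite{LS}, \cite{GS} and \cite{Wo}. The integral inequality (\ref{eq 12}) is due to Koiso \cite{Ko}. Averaging over collapsed directions goes back to \cite{CFG}, and the splitting of a perturbation of a cusp into an invariant part and a remainder is used in \cite{Ba14}.

In section 1 we describe the manifolds and the initial metrics and state the theorem. In section 2 we analyze the flow on a neck. In section 3 we compare the flow on $M$ with the flows on its necks and prove the theorem.

\section*{1. Closed manifolds with hyperbolic pieces}

Throughout the paper $n\geq 4$ and $m=n-1$.

\subsection*{1.1 The manifolds}

Let $(N,h)$ be a disjoint union of finitely many complete noncompact $n$-manifolds of finite volume and curvature $-1$. Each cusp has the form
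\[
[0,\infty)\times\Sigma,\qquad h=ds^2+e^{-2s}G,
\]
where $(\Sigma,G)$ is a closed flat $m$-manifold. We choose the cusps disjoint and so small that all the $(\Sigma,G)$ have the same volume $v_0$. Extend $s$ to a smooth function on $N$ which is negative outside the cusps, and put $N_r=\{s\leq r\}$.

Suppose that the cusps are divided into pairs, and that for each pair we are given an affine diffeomorphism between the two cross-sections. We then regard the two cross-sections as one manifold $\Sigma$ carrying two parallel metrics $G_-$ and $G_+$. Let $M$ be the closed manifold obtained from $N_0$ by making these identifications. The simplest example is the double of $N_0$.

\medskip\noindent\textbf{Remark}. Any diffeomorphism between closed flat manifolds is homotopic to an affine one, by Bieberbach's theorem. For orientable flat 3-manifolds it is isotopic to an affine one \cite{Wa}. So if $n=4$ and $M$ is orientable, it is no restriction to use affine gluings.

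\subsection*{1.2 Necks}

A metric on $J\times\Sigma$, where $J$ is an interval with coordinate $x$, is a \textbf{tube metric} if its lift to $J\times\mathbb{R}^m$ is invariant under the translations of $\mathbb{R}^m$. By a change of variables $(x,y)\mapsto(z(x),y+v(x))$, with each $v(x)$ a parallel vector field on $\Sigma$, it takes the form
\[
dz^2+G_z ,
\]
where each $G_z$ is a parallel metric. A prime denotes $\partial_z$. We put
\[
A=\tfrac12G^{-1}G',\qquad H=\tr A,\qquad a=|A|^2,\qquad
\Vol(\Sigma,G)=v_0e^{-m\sigma}.
\]
Thus $A$ is the shape operator of the cross-sections and $\sigma'=-H/m$. In a cusp we have $\sigma=s$ and $A=-I$. The endomorphisms $A$ and $A'$ are self-adjoint with respect to $G$. The curvature tensor is a sum of terms linear in $A'$ and terms quadratic in $A$, and
\[
\Ric(\partial_z,\partial_z)=-H'-a,\qquad \Ric|_{T\Sigma}=-(A'+HA),\qquad
R=-2H'-H^2-a. \tag{1}\label{eq 1}
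\]

Extend the two cusp metrics $ds^2+e^{-2s}G_\mp$ of a pair to all $s\in\mathbb{R}$. A \textbf{neck of depth $r$} is a complete tube metric on $\mathbb{R}\times\Sigma$ for which $\{\sigma\leq r\}$ consists of two disjoint ends, identified isometrically with the parts $\{s\leq r\}$ of these two cusps by changes of variables of the kind above. We have $A=-I$ on the left end and $A=I$ on the right end. Replacing $G_z$ by $e^{-2\rho}G_z$ turns a neck of depth $r$ into a neck of depth $r+\rho$. We call this \textbf{shrinking} the neck by $e^{-\rho}$.

Necks exist. Indeed, join $G_-$ to $G_+$ by a path $\tilde G_z$ of parallel metrics of volume $v_0$ which is constant for large $|z|$. Then take $G_z=e^{-2\sigma(z)}\tilde G_z$, where $\sigma'=1$ for $z\ll0$ and $\sigma'=-1$ for $z\gg0$. More generally, any tube metric which agrees with the two cusps outside a compact set is a neck of some depth.

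Given a neck of depth $r>0$ for each pair of cusps, remove the ends $\{s<0\}$ and attach what is left to $N_0$. This gives a metric on $M$ which contains $N_r$ isometrically. We call it a \textbf{model of depth $r$}, and we call the attached parts its \textbf{tubes}. On a model we extend $\sigma$ by putting $\sigma=s$ on $N_0$.

\subsection*{1.3 The long time behavior}

\begin{theorem}
Let $M$ be as in \S1.1. Choose any neck of depth $0$ for each pair of cusps, and let $g_\rho$ be the model obtained after shrinking these necks by $e^{-\rho}$. If $\rho$ is sufficiently large and $g_0$ is a smooth metric on $M$ with $|g_0-g_\rho|_{g_\rho}\leq e^{-2\rho}$, then the Ricci flow $g(t)$ with $g(0)=g_0$ exists for all $t\geq0$. Moreover there are positive constants $c$, $C$, $C_j$ such that the following hold for all large $t$.

(a) $|\Rm(g(t))|\leq C/t$.

(b) There are a number $r(t)\geq c\log t$ and an embedding $\varphi_t:N_{r(t)}\to M$ such that, for every $j$,
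\[
\Bigl\|\frac{\varphi_t^*g(t)}{2(n-1)t}-h\Bigr\|_{C^j(N_{r(t)},h)}\leq C_j\,t^{-c}.
\]

(c) The complement of the image of $\varphi_t$ is a union of products $J\times\Sigma$, one for each pair of cusps, whose cross-sections are isotopic to the gluing hypersurfaces. With respect to $g(t)/t$, the volume of this complement and the diameters of the cross-sections are at most $Ct^{-c}$.
\end{theorem}

It follows that the volume of $g(t)/(2(n-1)t)$ tends to $\Vol(N,h)$. Hence the volume-normalized flow has bounded curvature for all time; that is, it is non-singular in the sense of \cite{Ha99}. Taking doubles, we see that every cusped hyperbolic $n$-manifold is a pointed limit of a rescaled Ricci flow on a closed manifold.

\section*{2. The Ricci flow on a neck}

We work with the normalized flow
\[
\partial_\tau g=-2(\Ric+mg), \tag{2}\label{eq 2}
\]
for which $h$ is stationary. If $g(\tau)$ solves (\ref{eq 2}), then $(1+2mt)g(\tau)$ with $\tau=\frac1{2m}\log(1+2mt)$ solves the Ricci flow.

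We use the following standard facts. A complete metric of bounded curvature has a unique flow of bounded curvature, which continues as long as the curvature stays bounded (\cite{Sh}, \cite{CZ}). On such a flow the maximum principle holds for subsolutions which are bounded above. A curvature bound gives bounds for all derivatives of the curvature at positive times. It gives them up to time $0$ in the interior of a region where they hold initially (Shi's estimates and Lu's version of them, see Chapter 3 of \cite{MT}). Local estimates are always applied after pulling back by the exponential map, so their constants do not depend on the injectivity radius.

\subsection*{2.1 The evolution equations}

Start (\ref{eq 2}) at a neck written as $dz^2+G_z$. The translations of $\mathbb{R}^m$ and the map $y\mapsto-y$ are isometries of the universal cover. By uniqueness, the solution is therefore a tube metric with no mixed terms. From (\ref{eq 1}) we get
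\[
\partial_\tau G=2GW,\quad W=A'+HA-mI,\qquad
\partial_\tau(dz)=\kappa\,dz,\quad \kappa=H'+a-m. \tag{3}\label{eq 3}
\]
Here $\partial_\tau$ is taken at fixed $x$, so $[\partial_\tau,\partial_z]=-\kappa\,\partial_z$. Differentiating $G'=2GA$ in $\tau$ gives $\partial_\tau A=W'+2[A,W]-\kappa A$, that is,
\[
\partial_\tau A=A''+HA'+(m-a)A+2[A,A']. \tag{4}\label{eq 4}
\]
Write $\Box=\partial_\tau-\Delta$. For a function $u$ of $x$ we have $\Delta u=u''+Hu'$. Taking traces in (\ref{eq 3}) and (\ref{eq 4}), we find
\[
\Box\sigma=m,\qquad \Box H=(m-a)H,\qquad \Box a=-2|A'|^2+2(m-a)a. \tag{5}\label{eq 5}
\]
Put $K=2(m+1)\sqrt{2m+1}$.

\begin{proposition}
The flow (\ref{eq 2}) of a neck exists for all $\tau\geq0$. Let $a_0$ be the initial supremum of $a$. With $C$ depending only on $n$ and on the initial bounds for $|A|$ and $|A'|$, we have:

(i) $a\leq m+(a_0-m)_+e^{-2m\tau}$ and $|A'|^2\leq K^2/16+Ce^{-2\tau}$;

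(ii) $\max\sigma(\cdot,\tau)\geq\max\sigma(\cdot,0)+\tau-C$;

(iii) an inequality $e^{2\sigma}G\leq\Lambda G_-$, with $\Lambda$ constant, is preserved;

(iv) if $a_0\leq2m$, the distance $\lambda$ between two fixed cross-sections satisfies $\lambda(\tau)\leq e^{1/2}(\lambda(0)+3m\tau)$.
\end{proposition}

\begin{proof}
All derivatives of the curvature of a neck are bounded. Hence $A$ and $A'$ are bounded on any compact time interval on which the curvature is bounded. The estimate for $a$ follows from (\ref{eq 5}).

Let $B=A'$. From (\ref{eq 4}),
\[
\partial_\tau B=B''+HB'+2(m-a)B-2\tr(AB)A+2[A,B'].
\]
Since $GB$ is symmetric, we have $B'=S-[A,B]$ with $S$ self-adjoint, while $[A,B]$ is skew-adjoint. Therefore
\[
\tr(B'B')=|S|^2-|[A,B]|^2,\qquad \tr(B[A,B'])=-|[A,B]|^2,
\]
and
\[
\Box|B|^2=-2|S|^2-2|[A,B]|^2+4(m-a)|B|^2-4\tr(AB)^2\leq4m|B|^2 .
\]
The function $\Phi=|B|^2+(2m+1)a$ thus satisfies
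\[
\Box\Phi\leq-2\Phi+(4m+2)(m+1-a)a\leq-2\Phi+K^2/8 .
\]
This proves (i). In particular the curvature stays bounded, and the flow exists for all time.

The function $Y=R+mn$ satisfies $\Box Y=2|\Ric+mg|^2-2mY$, so $Y\geq-Ce^{-2m\tau}$. The function $\sigma$ tends to $-\infty$ at both ends. At a maximum of $\sigma$ we have $H=0$, and (\ref{eq 1}) gives $H'\leq mn/2+Ce^{-2m\tau}$. At such a point
\[
\partial_\tau\sigma=m-\frac{H'}{m}\geq\frac{m-1}{2}-Ce^{-2m\tau}.
\]
Since $m\geq3$, this proves (ii).

For a fixed $v\in\mathbb{R}^m\setminus\{0\}$ let $\ell=\frac12\log G(v,v)$. Then
\[
\ell''=\frac{G(A'v,v)+2G(Av,Av)}{G(v,v)}-2(\ell')^2\geq\frac{G(A'v,v)}{G(v,v)} .
\]
By (\ref{eq 3}) we get $\Box\ell\leq-m$. So $\Box(\ell+\sigma)\leq0$, which gives (iii).

Finally, if $a_0\leq 2m$ then $|H|\leq\sqrt2\,m$, and
\[
\frac{d\lambda}{d\tau}=\int(H'+a-m)\,dz\leq3m+me^{-2m\tau}\lambda .
\]
Integrating gives (iv).
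\end{proof}

By (i), the quantities $|\Rm|$, $|\nabla\sigma|$, $|\nabla^2\sigma|$ and $|\partial_\tau\sigma|$ are bounded for all time in terms of the initial bounds for $|A|$ and $|A'|$.

\subsection*{2.2 The ends of a neck}

\begin{proposition}
Let $\bar g(\tau)$ be the flow of a neck of depth $r$. On both ends, for $s\leq r-2$ and $0\leq\tau\leq T$, we have
\[
|\nabla^j(\bar g(\tau)-h)|\leq Ce^{2(s-r)},
\]
where $C$ depends only on $n$, $j$, $T$ and the initial bounds for $|A|$ and $|A'|$. The same holds for time derivatives.
\end{proposition}

\begin{proof}
The tensor $Z=\Ric+m\bar g$ satisfies the linear equation $\partial_\tau Z=\Delta_LZ-2mZ$, where $\Delta_L$ is the Lichnerowicz Laplacian. Hence $\Box|Z|\leq C|Z|$. Initially $Z$ is bounded and vanishes on $\{\sigma\leq r\}$. For large $C'$ the function $e^{C'(\tau+1)}e^{2(\sigma-r)}$ is a supersolution which dominates $|Z|$ at $\tau=0$. Since $|\sigma-s|\leq C\tau$ on the ends, we get $|Z|\leq Ce^{2(s-r)}$ there.

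On $\{s\leq r-1\}$ all derivatives of the curvature are bounded up to $\tau=0$, and $Z$ vanishes initially. Linear parabolic estimates therefore give the same bound for the derivatives of $Z$ on $\{s\leq r-2\}$. Now integrate $\partial_\tau\bar g=-2Z$.
\end{proof}

\subsection*{2.3 The retreat of the non-hyperbolic region}

Fix
\[
\beta=\tfrac43 .
\]
We use that $\beta<2$, that $2\beta<m$, and that $\beta(m-\beta)\geq\frac{20}{9}>2$. The last two inequalities are where we need $n\geq4$. For a parameter $\rho$, put
\[
\psi=e^{\beta(\sigma-\rho)} .
\]
From (\ref{eq 5}) we get
\[
\Box\psi=\Bigl(\beta m-\beta^2\frac{H^2}{m^2}\Bigr)\psi . \tag{6}\label{eq 6}
\]

We shall choose three large constants $L$, $D$ and $\rho_*$, in this order, and we assume $\rho\geq\rho_*$. Let $C_0$ be a bound for $|\partial_\tau\sigma|$ along every flow of a neck which initially satisfies (T1) below. Put
\[
\Theta=(C_0+1)(L+1)+4,\qquad \eta=e^{-\beta D}.
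\]
A model is \textbf{$\rho$-admissible} if it has depth $\rho-D$ and each of its necks satisfies the following conditions.

\medskip
(T1) $a\leq2m$ and $|A'|\leq K$.

(T2) The set $\{\sigma<\rho\}$ consists of two ends. On the left one $|A+I|\leq\psi$, and on the right one $|A-I|\leq\psi$.

(T3) $\max\sigma\geq\rho+\Theta$.

(T4) $e^{2\sigma}G\leq e^{\rho/2}G_-$.

(T5) The tube has length at most $e^\rho$.
\medskip

\noindent From now on $C$ denotes constants which depend only on $N$ and the gluings, and $C_L$ denotes constants which may also depend on $L$. Neither kind depends on $D$ or $\rho$.

\begin{proposition}
Consider the flow of a neck of a $\rho$-admissible model. Let $x_0$ be a point where $\sigma(\cdot,0)$ is maximal. For $0\leq\tau\leq L+1$ we have $\sigma(x_0,\tau)\geq\rho+4$, and
\[
|A+I|\leq Ce^{-\tau/3}\psi\ \text{ for } x\leq x_0,\qquad
|A-I|\leq Ce^{-\tau/3}\psi\ \text{ for } x\geq x_0 .
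\]
For $\tau\geq1$ the same bounds hold for the derivatives of $A$ of orders $1$ to $4$.
\end{proposition}

\begin{proof}
By symmetry it is enough to consider $x\leq x_0$. Let $E=A+I$, so that $|E|^2=a+2H+m$. By (\ref{eq 5}),
\[
\Box|E|^2=-2|A'|^2+2(m-a)(a+H).
\]
If $a\geq m$, then $a+H\geq a-\sqrt{ma}\geq0$ and the last term is nonpositive. If $a<m$, we use $2(a+H)=|E|^2-(m-a)\leq|E|^2$. Since $\bigl||E|'\bigr|\leq|A'|$, in both cases we obtain
\[
\Box|E|\leq\tfrac12(m-a)_+|E| \tag{7}\label{eq 7}
\]
wherever $E\neq0$. No smallness of $E$ is needed here.

We have $H^2\leq ma$, and $a\leq2m$ by Proposition 1. The function
\[
\beta m-\frac{\beta^2a}{m}-\frac12(m-a)_+
\]
is piecewise linear in $a$. At $a=0$, $m$ and $2m$ it is at least $\frac52$, $\frac{20}9$ and $\frac49$ respectively. So by (\ref{eq 6}), the function $\Psi=3\sqrt m\,e^{-\tau/3}\psi$ is a supersolution of (\ref{eq 7}) on the whole neck.

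Note that $|E|\leq3\sqrt m$ everywhere. With (T2), this gives $|E|\leq\Psi$ at $\tau=0$ for $x\leq x_0$. By (T3) and the choice of $\Theta$, we have $\sigma(x_0,\tau)\geq\rho+L+5$. Hence $e^{-\tau/3}\psi\geq1$ at $x_0$, and $|E|\leq\Psi$ there. The maximum principle gives $|E|\leq\Psi$ for $x\leq x_0$.

Since $m-a=\tr(E(I-A))$, equation (\ref{eq 4}) is a homogeneous linear parabolic system for $E$. For $\tau\geq\frac12$ its coefficients and their derivatives are bounded, by Shi's estimates. The derivative bounds follow from the interior estimates for this system. Near $x_0$ they follow directly from Shi's estimates, because $\Psi$ is bounded below there.
\end{proof}

In particular, if $\Rm_{-1}$ denotes the curvature tensor of constant curvature $-1$, then on the whole neck
\[
|\Rm-\Rm_{-1}|\leq C\psi\qquad\text{for } 1\leq\tau\leq L+1. \tag{8}\label{eq 8}
\]

\section*{3. The Ricci flow on the closed manifold}

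Let $\mathcal U(\rho)$ be the set of smooth metrics $g$ on $M$ such that
\[
|g-\bar g|_{\bar g}<\min(\psi,\eta)
\]
for some $\rho$-admissible model $\bar g$. Our strategy is to show that in time $L$ the flow carries $\mathcal U(\rho)$ into $\mathcal U(\rho+1)$, up to a diffeomorphism.

\subsection*{3.1 Comparison with the flows of the necks}

Let $\bar g$ be a model of depth $r$, and let $\bar g(\tau)$ denote the flow of its necks. Define a metric $\tilde g(\tau)$ on $M$ to be $h$ on $N_0$ and $\bar g(\tau)$ outside $N_1$, interpolating with a fixed cutoff function of $s$. Interpolate between $s$ and $\sigma(\cdot,\tau)$ in the same way, so that $\sigma$ is defined on $M$. Then $\tilde g(0)=\bar g$. The error
\[
F=\partial_\tau\tilde g+2\Ric(\tilde g)+2m\tilde g
\]
is supported in $\{0\leq s\leq1\}$. By Proposition 2, on any fixed time interval $F$ and its derivatives are $O(e^{-2r})$.

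Norms and covariant derivatives will now refer to $\tilde g(\tau)$. We solve the normalized Ricci--DeTurck flow with background $\tilde g(\tau)$,
\[
\partial_\tau g=-2(\Ric(g)+mg)+\mathcal L_Vg,\qquad
V^l=g^{ij}\bigl(\Gamma_{ij}^l(g)-\Gamma_{ij}^l(\tilde g)\bigr).
\]
Its solutions differ from those of (\ref{eq 2}) by diffeomorphisms isotopic to the identity. By Shi's formula \cite{Sh}, the difference $k=g-\tilde g$ satisfies, as long as $|k|\leq\frac12$,
\[
\partial_\tau k=g^{ij}\nabla_i\nabla_jk+\mathcal Rk+Q-F,\qquad
|Q|\leq C'(|k|^2+|\nabla k|^2). \tag{9}\label{eq 9}
\]
Here $C'$ depends only on a curvature bound for $\tilde g$, and $\mathcal R$ is an algebraic operator determined by the curvature of $\tilde g$. Where $\tilde g$ has curvature $-1$, it is given by $\mathcal Rk=2k-2(\tr k)\tilde g$.

\begin{proposition}
Suppose that $|A|+|A'|\leq K'$ on the necks of $\bar g$, and that $r$ is large in terms of $K'$ and $T$. There are constants $\varepsilon_0$, $C'$, $C'_j$, depending only on $N$ and $K'$, such that the following hold on $[0,T]$ as long as $|k|\leq\varepsilon_0$.

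(i) Let $w$ be a positive constant or a positive multiple of $e^{\beta\sigma}$. If $|k|\leq w$ at $\tau=0$ and $|F|\leq w$, then $|k|\leq e^{C'(\tau+1)}w$.

(ii) The solution can be continued. For $\tau\geq1$ we have
\[
|\nabla^jk|(p,\tau)\leq C'_j\bigl(\sup\nolimits_P|k|+\|F\|_{C^{j+1}(P)}\bigr),
\qquad P=B(p,1)\times[\tau-\tfrac12,\tau].
\]
\end{proposition}

\begin{proof}
For small $\varepsilon_0$ the gradient terms in the evolution of $|k|^2$ have the favorable sign, and (\ref{eq 9}) gives
\[
(\partial_\tau-g^{ij}\nabla_i\nabla_j)|k|^2\leq C'|k|^2+|F|^2 .
\]
The quantities $\nabla\sigma$, $\nabla^2\sigma$ and $\partial_\tau\sigma$ are bounded. So after enlarging $C'$, the function $e^{2C'(\tau+1)}w^2$ is a supersolution. This gives (i).

A solution which stays $C^0$-close to a smooth background satisfies interior derivative estimates, and hence can be continued (\cite{Sh}, \cite{Si}). At positive times the background has bounded geometry, by Proposition 1 and Shi's estimates. So (\ref{eq 9}) can be regarded on $P$ as a linear system for $k$ with controlled coefficients and source $-F$. The Schauder estimates give (ii).
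\end{proof}

\subsection*{3.2 Decay of the perturbation}

Put $\varepsilon=Ce^{-L/20}+C_L\eta$, where the constants may increase from line to line. We can make $\varepsilon$ as small as we wish by choosing first $L$ and then $D$.

\begin{proposition}
Let $g(0)\in\mathcal U(\rho)$, with $D$ and $\rho_*$ sufficiently large. Then the solution exists on $[0,L+1]$, and for $j\leq4$ we have
\[
|\nabla^jk|\leq Ce^{C\tau}\min(\psi,\eta)\qquad\text{for }1\leq\tau\leq L+1. \tag{10}\label{eq 10}
\]
Moreover $|\nabla^jk|\leq\varepsilon\psi$ at $\tau=L$.
\end{proposition}

\begin{proof}
The error $F$ and its first five derivatives are bounded by $C_Le^{-2(\rho-D)}$. On the support of $F$ the weight $\psi$ is comparable to $e^{-\beta\rho}$. Since $\beta<2$, these derivatives are at most $\eta\psi$ when $\rho_*$ is large. Apply Proposition 4 with $w=\eta$ and with $w=\psi$. If $D$ is large, then $|k|$ never reaches $\varepsilon_0$, and we obtain (\ref{eq 10}).

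Each of the terms $(g^{ij}-\tilde g^{ij})\nabla_i\nabla_jk$, $Q$ and $(\Rm-\Rm_{-1})*k$ is a product of a factor bounded by $C_L\eta$ and a factor bounded by $C_L\psi$. This follows from (\ref{eq 8}) and (\ref{eq 10}), together with Proposition 2 on $N_1$. Hence on all of $M$, for $1\leq\tau\leq L$,
\[
\bigl|\partial_\tau k-\Delta k-2k+2(\tr k)\tilde g\bigr|\leq C_L\eta\psi . \tag{11}\label{eq 11}
\]
We use this first on the thick part and then on the tubes.

\medskip
\emph{The thick part.} Let $u^0$ be a compactly supported trace-free symmetric 2-tensor on $(N,h)$. Integration by parts gives
\[
\int\nabla_iu^0_{jl}\nabla_ju^0_{il}=\int|\operatorname{div}u^0|^2+n\int|u^0|^2,
\]
and the left side is at most $\int|\nabla u^0|^2$. Treating the trace separately, we get for every compactly supported symmetric 2-tensor $u$
\[
\int|\nabla u|^2-2|u|^2+2(\tr u)^2\ \geq\ (n-2)\int|u|^2\ \geq\ 2\int|u|^2. \tag{12}\label{eq 12}
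\]

Let $u=\chi k$, where $\chi$ is a cutoff function of $s$ which equals $1$ on $N_{\rho/2}$ and vanishes outside $N_{\rho/2+1}$. We regard $u$ as a tensor on $N$. By Proposition 2, on $N_{\rho/2+1}$ the metrics $\tilde g$ and $h$ differ by at most $\eta$ in $C^2$ once $\rho_*$ is large. So with respect to $h$,
\[
\partial_\tau u=\Delta u+2u-2(\tr u)h+S,\qquad
|S|\leq C_L\bigl(\eta+\mathbf 1_{\{\rho/2\leq s\leq\rho/2+1\}}\bigr)e^{\beta(s-\rho)}.
\]
The volume of the cross-sections is $v_0e^{-ms}$, and $m-2\beta\geq\frac13$. Therefore, for large $\rho_*$,
\[
\|u(1)\|_{L^2}\leq Ce^{-\beta\rho},\qquad
\|S\|_{L^2}\leq C_L(\eta+e^{-\rho/12})e^{-\beta\rho}\leq C_L\eta e^{-\beta\rho}.
\]
By (\ref{eq 12}) we get $\|u(\tau)\|_{L^2}\leq(Ce^{-2\tau}+C_L\eta)e^{-\beta\rho}$. Now apply the local parabolic estimate on the fixed compact set $N_3$, using (\ref{eq 10}) instead when $\tau\leq2$. This gives
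\[
|k|\leq(Ce^{-2\tau}+C_L\eta)\psi\qquad\text{on }N_2,\quad 1\leq\tau\leq L. \tag{13}\label{eq 13}
\]

\medskip
\emph{The tubes.} Outside $N_2$, (\ref{eq 11}) and Kato's inequality give
\[
\Box|k|\leq2|k|+C_L\eta\psi \tag{14}\label{eq 14}
\]
wherever $k\neq0$. The time dependence of the norm contributes to the last term, by (\ref{eq 8}). Let
\[
\Psi=(C_1e^{-\tau/20}+C_2\eta)\psi .
\]
By (\ref{eq 10}) and (\ref{eq 13}), we can choose $C_1\geq1$ independent of $L$, and $C_2$ depending on $L$, so that $|k|<\Psi$ at $\tau=1$ and on $N_2$. We also take $C_2$ larger than ten times the constant in (\ref{eq 14}).

Suppose that $|k|=\Psi$ for the first time at some point. At this point $e^{-L/20}\psi\leq|k|\leq C_L\eta$. So $\psi$ is very small there if $D$ is large, and Proposition 3 gives $H^2\leq1.05\,m^2$. By (\ref{eq 6}) we then have $\Box\psi\geq2.1\,\psi$ at this point. Hence
\[
\Box\Psi-2\Psi>\tfrac1{10}C_2\eta\psi,
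\]
which contradicts (\ref{eq 14}). Thus $|k|<\Psi$ on $M\times[1,L]$. The derivative bounds at $\tau=L$ follow from Proposition 4(ii).
\end{proof}

\subsection*{3.3 A deeper model}

\begin{proposition}
The constants $L$, $D$ and $\rho_*$ can be chosen so that for every $\rho\geq\rho_*$, if $g(0)\in\mathcal U(\rho)$ then $g(L)\in\mathcal U(\rho+1)$.
\end{proposition}

\begin{proof}
In this proof $\tilde g$, $k$, $\sigma$, $A$ and $\psi$ are taken at $\tau=L$.

\medskip
\emph{New coordinates.} By Proposition 3, at the points with $x\leq x_0$ and $\sigma\leq\rho+3$ we have $|A+I|\leq\frac12$, and so $\sigma'\geq\frac12$. Since $\sigma(x_0)\geq\rho+4$, these points form an end of the neck, on which $\sigma$ is a coordinate. Use the normal curves of the cross-sections as coordinate lines. Then
\[
\bar g(L)=\frac{m^2}{H^2}\,d\sigma^2+G_\sigma,\qquad
\partial_\sigma(e^{2\sigma}G)=2e^{2\sigma}G\Bigl(I-\frac mHA\Bigr).
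\]
The last factor and its derivatives are $O(\varepsilon\psi)$ by Proposition 3. Also $e^{2\sigma}G\to G_-$ as $\sigma\to-\infty$, by Proposition 2. Integrating from $-\infty$, we see that $\bar g(L)$ differs from $d\sigma^2+e^{-2\sigma}G_-$ by $O(\varepsilon\psi)$ in $C^2$. The same argument applies on the right end.

On $\{1\leq s\leq2\}$ the coordinates $s$ and $\sigma$ differ in $C^3$ by at most $C_Le^{-2(\rho-D)}$, which is less than $\varepsilon\psi$ for large $\rho_*$. Interpolating between them, we get an embedding $\varphi:N_{\rho+3}\to M$ which is the inclusion on $N_1$ and commutes with the translations in the cusps. It satisfies
\[
|\nabla^j(\varphi^*\tilde g-h)|\leq\varepsilon\psi,\qquad j\leq2. \tag{15}\label{eq 15}
\]

\medskip
\emph{Averaging.} Each $\Sigma$ is finitely covered by a torus. On a tube, let $\langle k\rangle$ be obtained by lifting $k$ to this cover and averaging over the translations. The result descends to the tube, because the deck group normalizes the translations. Since the translations are isometries of $\tilde g$, the tensor $\langle k\rangle$ satisfies the estimates of Proposition 5.

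Define $\bar g_1$ to be $\varphi_*h$ on $\varphi(N_{\rho+1-D})$ and $\tilde g+\langle k\rangle$ outside $\varphi(N_{\rho+2-D})$, interpolating with a fixed cutoff function of $\sigma$. This is a tube metric on each tube, and we extend it to a neck by the hyperbolic ends. On $\varphi(N_{\rho+2-D})$ we have $\psi\leq C\eta$. So (\ref{eq 15}) and Proposition 5 give, on $M$,
\[
|\nabla^j(\bar g_1-\tilde g)|\leq\min(\varepsilon\psi,\,C_L\eta),\qquad j\leq2. \tag{16}\label{eq 16}
\]
Let $\sigma_1$ and $A_1$ be the quantities belonging to $\bar g_1$, and put $\psi_1=e^{\beta(\sigma_1-\rho-1)}$. The differences $\sigma_1-\sigma$, $A_1-A$ and $A_1'-A'$ satisfy bounds of the same form as (\ref{eq 16}). In particular they are uniformly as small as we wish.

\medskip
\emph{The model $\bar g_1$ is $(\rho+1)$-admissible.} For large $L$, Proposition 1 shows that each neck of $\bar g(L)$ satisfies
\[
a\leq\tfrac32m,\qquad |A'|\leq\tfrac12K,\qquad
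\max\sigma\geq\rho+\Theta+2,\qquad e^{2\sigma}G\leq e^{\rho/2}G_-,
\]
and that its tube has length at most $e^{1/2}(e^\rho+3mL)$. These are (T1), (T3), (T4) and (T5) for the parameter $\rho+1$, each with room to spare. By (\ref{eq 16}) they hold for $\bar g_1$.

Outside the two ends $\{\sigma\leq\rho+3\}$ we have $\sigma_1>\rho+2$. On these ends, with the appropriate sign,
\[
|A_1\pm I|\leq\varepsilon\psi\leq\min(\psi_1,\tfrac12).
\]
So $\sigma_1$ is strictly monotone on each of them. This gives (T2), and it shows that $\bar g_1$ has depth $\rho+1-D$.

\medskip
\emph{The new perturbation.} On $\varphi(N_{\rho+2-D})$ we have $\psi\leq C\min(\psi_1,\eta)$, and hence
\[
|g(L)-\bar g_1|\leq\varepsilon\psi\leq\tfrac12\min(\psi_1,\eta).
\]
On the rest of $M$ we have $\psi_1\geq\eta$ and $g(L)-\bar g_1=k-\langle k\rangle$. There $\sigma\geq\rho-D$, so the covering tori have diameter at most $Ce^{\rho/4-\sigma}\leq Ce^{D-3\rho/4}$. A translation field $v$ satisfies $|\nabla v|\leq C|v|$ by (T1), so $|\mathcal L_vk|\leq C|v|(|k|+|\nabla k|)$. With (\ref{eq 10}) this gives
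\[
|k-\langle k\rangle|\leq C_L\,\eta\,e^{D-3\rho/4}\leq\tfrac12\eta
\]
once $\rho_*$ is large. By (\ref{eq 16}) the norms defined by $\tilde g$ and $\bar g_1$ are nearly equal. Hence $g(L)\in\mathcal U(\rho+1)$.
\end{proof}

\subsection*{3.4 Proof of Theorem 1}

Fix $L$, $D$ and $\rho_*$ as in Proposition 6. We first show that the flow enters one of the sets $\mathcal U(\rho_1)$. Let $C_*$ denote constants which may depend on the chosen necks, but not on $\rho$ or on the constant $\Lambda$ below.

Shrinking a neck commutes with the flow and does not change $A$. By Proposition 1 there is therefore a time $T$, independent of $\rho$, at which the necks of $g_\rho$ satisfy $a\leq\frac32m$ and $|A'|\leq\frac12K$. Form $\tilde g(\tau)$ from the model $g_\rho$, which has depth $\rho$. Apply Proposition 4 with $w=C_*e^{-2\rho}$. For large $\rho$, the solution starting at $g_0$ exists on $[0,T]$, and
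\[
|g(T)-\tilde g(T)|\leq C_*e^{-2\rho}. \tag{17}\label{eq 17}
\]

Put $\rho_1=\rho-\Lambda$. Let $\bar g_1$ be $h$ on $N_{\rho_1-D}$ and $\tilde g(T)$ outside $N_{\rho_1-D+1}$, with a cutoff in between. Let $\sigma_1$ belong to $\bar g_1$, and put $\psi_1=e^{\beta(\sigma_1-\rho_1)}$. By Proposition 2, on $N_{\rho-2}$ both $\bar g_1$ and $\tilde g(T)$ differ from $h$ in $C^2$ by at most $C_*e^{2(s-\rho)}$.

Now fix $\Lambda$ large. The last bound is then small on $N_{\rho-\Lambda/2}$, and since $\beta<2$ it is a small multiple of $e^{\beta(s-\rho_1)}$ on $N_{\rho_1+2}$. Outside $N_{\rho-\Lambda/2}$ we have
\[
\sigma_1\geq\rho-\Lambda/2-C_*\geq\rho_1+\Theta .
\]
It follows that $\bar g_1$ is a model of depth $\rho_1-D$ which satisfies (T1), (T2) and (T3) with parameter $\rho_1$. It also follows that $|\tilde g(T)-\bar g_1|\leq\frac13\min(\psi_1,\eta)$, because this difference is supported in $N_{\rho_1-D+1}$.

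Next let $\rho$ be large. The tensor $e^{2\sigma_1}G$ is bounded independently of $\rho$, and the tubes have length at most $C_*\rho$. So (T4) and (T5) hold, and $\rho_1\geq\rho_*$. Since $\beta<2$, the bound (\ref{eq 17}) is at most $\frac13\min(\psi_1,\eta)$. Hence $g(T)\in\mathcal U(\rho_1)$.

By Proposition 6 and induction, the solution of (\ref{eq 2}) exists for all time. At $\tau=T+iL$ it lies in $\mathcal U(\rho_i')$, where $\rho_i'=\rho_1+i$, after pulling back by a diffeomorphism isotopic to the identity.

Consider the time interval $[T+iL+1,\,T+(i+1)L+1]$. These intervals cover all large times. On this interval we apply Proposition 5, and we write $\rho'=\rho_i'$. Constants may now depend on everything except $i$. By (\ref{eq 10}) and Proposition 1, the curvature of the normalized flow is bounded. This gives (a).

Proposition 4(ii) gives (\ref{eq 10}) for every $j$, with constants depending on $j$. Together with Proposition 2, it yields
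\[
\|g-h\|_{C^j(N_{\rho'/2})}\leq C_je^{-\beta\rho'/2}.
\]
The complement of $N_{\rho'/2}$ is a union of products $J\times\Sigma$, on which $\sigma\geq\rho'/2-C$. By (T4), (T5) and Proposition 1, their cross-sections have diameter at most $Ce^{\rho'/4-\rho'/2}=Ce^{-\rho'/4}$, and their volume is at most
\[
Ce^{\rho'}e^{-m\rho'/2}\leq Ce^{-\rho'/2}.
\]
The cross-sections are isotopic to the gluing hypersurfaces, since each step has changed them only by a diffeomorphism isotopic to the identity. Finally,
\[
\rho'\geq\frac{\tau}{L}-C\geq\frac{\log t}{2mL}-C,
\]
and the scale factors $1+2mt$ and $2mt$ have ratio $1+O(1/t)$. Taking $r(t)=\rho'/2$, we obtain (b) and (c). \ \rule{0.5em}{0.5em}

\section*{4. Conclusion}

On every closed manifold of dimension $n\geq4$ which is glued affinely from cusped hyperbolic pieces, there is an open set of metrics from which the Ricci flow recovers the pieces. The solutions are of Type III, as are the immortal locally homogeneous ones in \cite{IJL}. Unlike those, they have a thick part and a thin part at the same time. The limit depends neither on the gluing maps nor on the shape of the initial necks.

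Theorem 1 does not cover all initial metrics. Some restriction is necessary, since an arbitrary metric can develop a singularity in finite time. We have not shown that every Type III solution on these manifolds has the same limit, and we have not identified the limit at the center of a neck. It would also be of interest to treat decompositions with complex hyperbolic pieces, whose cusps have nilpotent cross-sections, or with collapsing pieces such as $H^3\times\mathbb{R}$. Both cases would require a substitute for the barrier in Proposition 3.

\end{document}
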